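# Mapping class groups of simply connected 4-manifolds need not be residually finite

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $n\ge 11$, the smooth mapping class group of $2\mathbb{CP}^2\# n\overline{\mathbb{CP}}{}^2$ is neither residually finite nor linear. The intersection of its finite-index subgroups contains the square of a Dehn twist along $\Sigma(2,3,7)$ and surjects onto a free abelian group of infinite rank. The symplectic mapping class group of a polarized K3 surface of any sufficiently large degree is also neither residually finite nor linear. Both proofs use Konno's construction of Seiberg–Witten characteristic classes, in the first case that his hypothesis on $b^+$ excludes.

## 1. Introduction

For a closed oriented smooth manifold $X$, put $\mathrm{Mod}(X)=\pi_0\mathrm{Diff}^+(X)$. The *finite residual* $R(G)$ of a group $G$ is the intersection of its finite-index subgroups. The group is *residually finite* if $R(G)=1$. We settle the question of whether $\mathrm{Mod}(X)$ must be residually finite for a closed simply connected 4-manifold $X$, and the corresponding symplectic question.

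### Previously known results

Mapping class groups of surfaces are residually finite (Grossman [Gr]). For simply connected manifolds of dimension at least six, Sullivan [Su] showed that $\mathrm{Mod}(X)$ agrees with an arithmetic group up to finite index and finite kernel. Its finite residual is therefore *finite*. Krannich and Randal-Williams [KRW] used a theorem of Deligne [De] to show that it can be nontrivial, for $\#^g(S^m\times S^m)$ with $m\equiv5 \pmod 8$ and $g\ge5$.

For a closed simply connected 4-manifold, the topological mapping class group is $O(H^2(X;\mathbb Z))$, by Freedman, Perron and Quinn [F, P, Qu]. It is linear and residually finite. The main structural results on the smooth group are the following; see the survey [K3].

* The Torelli group, which is the kernel of the action on cohomology, can be infinitely generated (Ruberman [R]). So can the whole group (Baraglia [B2], Konno [K2]). The case $b^+=2$ is studied by Qiu [Qi] and Baraglia–Tomlin [BT].
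* For $X=2\mathbb{CP}^2\#n\overline{\mathbb{CP}}{}^2$ with $n\ge11$, the map $\mathrm{Mod}(X)\to O(H^2(X;\mathbb Z))$ does not split (Baraglia [B2]).
* Dehn twists along Seifert 3-manifolds such as $\Sigma(2,3,7)$ can have infinite order in closed 4-manifolds (Konno–Lin–Mukherjee–Muñoz-Echániz [KLMM]).
* Recently, Kang–Park–Taniguchi [KPT] proved that $\mathrm{Mod}(S^4)\neq1$, using a homomorphism to $\mathbb Z/2$.

For K3 surfaces, the group of smoothly trivial symplectic mapping classes can be infinite (Seidel [Se]) and infinitely generated (Sheridan–Smith [SS], Smirnov [Sm]).

None of these results rules out residual finiteness or linearity. To my knowledge, no closed simply connected 4-manifold was known whose smooth or symplectic mapping class group fails either property.

### New results

Let $\widetilde{\mathrm{Sp}}_4(\mathbb Z)$ be the preimage of $\mathrm{Sp}_4(\mathbb Z)$ in the universal cover of $\mathrm{Sp}_4(\mathbb R)$. The *Dehn twist* along an embedded Brieskorn sphere $Y$ is the diffeomorphism $(y,t)\mapsto(e^{2\pi it}y,t)$ of a collar $Y\times[0,1]$, defined by the Seifert circle action, smoothed and extended by the identity.

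**Theorem A.** *Let $X=2\mathbb{CP}^2\#n\overline{\mathbb{CP}}{}^2$ with $n\ge11$. There is an embedded $\Sigma(2,3,7)\subset X$ whose Dehn twist $\tau$ has the following properties.*

1. *The class $\tau$ has infinite order and is central in a subgroup of $\mathrm{Mod}(X)$ isomorphic to a finite-index subgroup of $\widetilde{\mathrm{Sp}}_4(\mathbb Z)$.*
2. *Every homomorphism from $\mathrm{Mod}(X)$ to a finite group, or to $GL_N$ of any field, kills $\tau^2$. In particular, $\mathrm{Mod}(X)$ is neither residually finite nor linear.*

*Moreover:*

3. *The finite residual $R(\mathrm{Mod}(X))$ surjects onto a free abelian group of infinite rank.*
4. *The map $\mathrm{Mod}(X)\to O(H^2(X;\mathbb Z))$ does not split over any finite-index subgroup.*

By Sullivan's theorem, an infinite finite residual cannot occur for simply connected manifolds of dimension at least six. Part (4) strengthens Baraglia's non-splitting theorem for these manifolds.

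**Theorem B.** *There is $d_0$ with the following property. Let $(S,\omega)$ be a Kähler K3 surface such that $[\omega]$ is a primitive integral class of square $2d$, with $d\ge d_0$. Then $\pi_0\mathrm{Symp}(S,\omega)$ contains a finite-index subgroup of $\widetilde{\mathrm{Sp}}_4(\mathbb Z)$. It has an element of infinite order that is killed by every homomorphism to a finite group, or to $GL_N$ of any field.*

### Method and credits

Konno [K1] considers a spin$^c$ structure of formal dimension $-k$ on a 4-manifold with $b^+\ge k+2$. Counting Seiberg–Witten solutions over $k$-cells gives a characteristic class of degree $k$. The diffeomorphisms need only preserve the isomorphism class of the spin$^c$ structure, because their lifts compose correctly modulo gauge.

We take $b^+=k+1$. The count then defines a class on the sphere bundle of chambers, and wall-crossing says that this class restricts to a generator on each fibre. For $b^+=2$, it follows that the action on cohomology lifts to an infinite cyclic cover of $O(2,n)$. This is a group-theoretic form of Baraglia's vanishing theorem for the Euler class of $H^+$ [B1]. For $b^+=3$ we prove a symplectic analogue, using Taubes's perturbations as boundary conditions, as Kronheimer [Kr] and Smirnov [Sm] do.

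We then use K3 periods to construct groups of mapping classes that are extensions of an arithmetic group by a cyclic group. The lift forces these groups to be Deligne's extensions. Baraglia–Konno [BK2] used periods in a similar way to lift isometries to $\mathrm{Mod}(K3)$. The circle bundle in Section 5 is modelled on Toledo's construction [To].

**Conventions.** Diffeomorphisms act on metrics, forms and cohomology by $(f^{-1})^*$. The lattice $U$ is the hyperbolic plane, and $E_8$ is negative definite. A *root* is a lattice vector of square $-2$. For a real quadratic space $V$, put $V_+=\{x\in V:x^2>0\}$.

## 2. Deligne's extension

Let $V$ have signature $(2,m)$. Then $V_+$ deformation retracts onto the unit circle of any positive 2-plane. Let $O^+(V)$ be the group of isometries acting trivially on $\pi_1(V_+)\cong\mathbb Z$. These are the isometries that preserve the orientation of positive 2-planes. Their lifts to the universal cover of $V_+$ form a central extension
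$$1\to\langle z\rangle\to\widetilde O(V)\to O^+(V)\to1,$$
where $z$ generates the deck group.

Let $L$ be the kernel of the map $\bigwedge^2\mathbb Z^4\to\mathbb Z$ given by the standard symplectic form. Give $L$ twice the wedge pairing. Then
$$L\cong U(2)\oplus U(2)\oplus\langle-4\rangle .$$
This lattice has signature $(2,3)$ and has no roots, since all squares are divisible by 4.

The group $\mathrm{Sp}_4(\mathbb R)$ acts on $L_{\mathbb R}$ with kernel $\pm1$. Whenever $L_{\mathbb R}\subset V$, we extend this action by the identity on $L^\perp$. The maximal compact subgroup, the unitary group of rank two, rotates a positive 2-plane by the determinant. So the orbit map $\mathrm{Sp}_4(\mathbb R)\to V_+$ is an isomorphism on $\pi_1$. Consequently, *the pullback of $\widetilde O(V)$ to $\mathrm{Sp}_4(\mathbb Z)$ is $\widetilde{\mathrm{Sp}}_4(\mathbb Z)$.*

**Theorem 2.1 (Deligne [De]).** *Every finite-index subgroup of $\widetilde{\mathrm{Sp}}_4(\mathbb Z)$ contains $z^2$.*

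In particular, this extension does not split over any finite-index subgroup $\Gamma'\subset \mathrm{Sp}_4(\mathbb Z)$. Otherwise $\Gamma'\times\langle z^3\rangle$ would contradict the theorem.

Throughout, $\Gamma\subset\mathrm{Sp}_4(\mathbb Z)$ is the principal congruence subgroup of level 4. It is finitely generated and torsion-free, and it acts faithfully on $L$. For $\gamma\in\Gamma$ we have $(\gamma-1)L\subset4L$. Since $4L^*\subset L$, it follows that $(\gamma-1)L^*\subset L$. Hence $\Gamma$, acting trivially on $L^\perp$, preserves every integral lattice containing $L$.

**Lemma 2.2.** *Let $L_{\mathbb R}\subset V$, and let $\rho:\mathfrak M\to O^+(V)$ be a homomorphism that lifts to a homomorphism $\lambda:\mathfrak M\to\widetilde O(V)$. Let $G\subset\mathfrak M$ be a subgroup such that $\rho(G)$ is a finite-index subgroup of $\Gamma$ and $G\cap\ker\rho=\langle\tau\rangle$ is cyclic.*

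*Then $\lambda(\tau)=z^k$ with $k\ne0$, and $\lambda$ embeds $G$ with finite index in $\widetilde{\mathrm{Sp}}_4(\mathbb Z)$. Every homomorphism from $G$ to a finite group, or to $GL_N$ of a field, kills $\tau^2$.*

*Proof.* We have $\lambda(\tau)=z^k$ for some $k$. If $k=0$, then $\lambda$ splits Deligne's extension over $\rho(G)$, which is impossible. So $k\ne0$. Hence $\lambda|_G$ is injective and its image has finite index.

By Theorem 2.1, the image of every finite-index subgroup of $G$ contains $z^2$, and therefore contains $z^{2k}=\lambda(\tau^2)$. Thus $\tau^2\in R(G)$. Finally, $G$ is finitely generated, and finitely generated linear groups are residually finite by Malcev's theorem. ∎

**Lemma 2.3.** *The lattice $L$ embeds primitively in $\Lambda_0:=U\oplus U\oplus E_8$.*

*Proof.* Realize $E_8$ as the vectors in $\mathbb Z^8\cup(\frac12+\mathbb Z)^8$ with even coordinate sum, with the negative of the Euclidean form. Put
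$$v_1=(2,0,0,0,0,0,0,0),\quad v_2=(0,1,1,1,1,0,0,0),\quad v_3=(0,1,-1,0,0,1,1,0).$$
These vectors are orthogonal and have square $-4$. Suppose that
$$rv_1+sv_2+tv_3=(2r,\,s+t,\,s-t,\,s,\,s,\,t,\,t,\,0)$$
lies in $E_8$. Then $2r,s,t\in\mathbb Z$, and the parity condition gives $r\in\mathbb Z$. So the $v_i$ span a primitive sublattice.

Let $e_i,e_i'$ be the standard bases of the two copies of $U$. The five vectors $e_i$ and $2e_i'+e_i+v_i$ (for $i=1,2$) and $v_3$ span a primitive copy of $L$. ∎

## 3. The Seiberg–Witten count gives a lift

### 3.1 The count

Let $X$ be a closed simply connected oriented smooth 4-manifold with $b=b^+(X)\in\{2,3\}$. Put $H=H^2(X;\mathbb R)$, so that $H_+\simeq S^{b-1}$. Fix a homology orientation and a characteristic class $c\in H^2(X;\mathbb Z)$ with
$$c^2=\sigma(X)+8. \tag{1}$$
The spin$^c$ structure with first Chern class $c$ is unique up to isomorphism. Its Dirac operator has complex index one, and its formal dimension is $1-b$.

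Let $\Pi$ be the space of pairs $(g,\eta)$, where $g$ is a metric and $\eta$ is a real $g$-self-dual 2-form. The Seiberg–Witten equations are $D_A\Phi=0$ and $F_A^++i\eta=q(\Phi)$. Put
$$w(g,\eta)=[\text{harmonic part of }\eta]-2\pi c^{+}\in H^+_g\subset H,$$
where $c^+$ is the projection of $c$ to the space $H_g^+$ of self-dual harmonic classes.

Reducible solutions exist exactly when $w=0$. Let $\Pi^\circ=\{w\ne0\}$. Since the space of metrics is contractible, $w:\Pi^\circ\to H_+$ is a weak homotopy equivalence. Call a parameter *empty* if the equations have no solution. By compactness, the empty parameters form an open set $\Pi^\varnothing\subset\Pi^\circ$.

Let $Q$ be a compact oriented $(b-1)$-manifold and let $\gamma:(Q,\partial Q)\to(\Pi^\circ,\Pi^\varnothing)$ be a map. After a small generic perturbation, the parametrized moduli space is a finite signed set. Write $\mathrm{sw}(\gamma)\in\mathbb Z$ for its count. We use the following standard facts.

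**(SW1)** The count is additive and invariant under bordism of such maps. It therefore defines a homomorphism $H_{b-1}(\Pi^\circ,\Pi^\varnothing;\mathbb Z)\to\mathbb Z$. A generic family of dimension less than $b-1$ consists of empty parameters [LL].

**(SW2)** An orientation-preserving diffeomorphism $f$ identifies the moduli spaces for $(c,\gamma)$ and $(fc,f\gamma)$, independently of its lift to the spin$^c$ structures [K1, §4]. The counts agree if $f$ preserves the homology orientation, and are opposite otherwise.

**(SW3)** For $Q=S^{b-1}$, one has $\mathrm{sw}(\gamma)=\pm\deg(w\circ\gamma)$, with a sign independent of $\gamma$.

Fact (SW3) is the families wall-crossing formula of Li–Liu [LL] for $b_1=0$ and Dirac index one; see also [BK1]. If $\gamma$ is extended generically over the ball, each transverse zero of $w$ contributes one end to the one-dimensional irreducible moduli space.

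### 3.2 A lifting lemma

**Lemma 3.1.** *Let $V$ have signature $(2,m)$, let $\mathcal G$ be a topological group, and let $\rho:\pi_0\mathcal G\to O^+(V)$ be a homomorphism. Suppose given:*

* *a connected, locally contractible $O^+(V)$-space $\Omega$, with an equivariant map $V_+\to\Omega$ inducing an isomorphism on $\pi_1$;*
* *a path-connected $\mathcal G$-space $\mathcal P$, a nonempty invariant subset $\mathcal P_0$, and an equivariant map $w:\mathcal P\to\Omega$;*
* *an integer $N(\gamma)$ for each path $\gamma$ in $\mathcal P$ with endpoints in $\mathcal P_0$.*

*Assume that:*

*(i) $N$ is additive under concatenation, odd under reversal, $\mathcal G$-invariant, and zero on paths contained in $\mathcal P_0$;*

*(ii) for a fixed identification $\pi_1\Omega=\mathbb Z$, every closed path satisfies $N(\gamma)=[w\gamma]$.*

*Then $\rho$ lifts to a homomorphism $\lambda:\pi_0\mathcal G\to\widetilde O(V)$.*

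*Proof.* The universal cover of $V_+$ is pulled back from the universal cover $\widetilde\Omega$. So $\widetilde O(V)$ is also the group of lifts of elements of $O^+(V)$ to $\widetilde\Omega$. Let $z$ correspond to $1\in\pi_1\Omega$.

For $g\in O^+(V)$ and a path $\beta$ in $\Omega$ from $x$ to $gx$, let $\langle g,\beta\rangle$ be the lift of $g$ that sends the initial point of a lift of $\beta$ to its final point. If $\beta'$ runs from $x$ to $g'x$, then
$$\langle g,\beta\rangle\langle g',\beta'\rangle=\langle gg',\ \beta*g\beta'\rangle. \tag{2}$$

Given $f\in\mathcal G$, choose $p\in\mathcal P_0$ and a path $\gamma$ from $p$ to $fp$. Define
$$\lambda(f)=\langle\rho(f),w\gamma\rangle\, z^{-N(\gamma)}. \tag{3}$$
By (ii), changing $\gamma$ changes the two factors by opposite powers of $z$. If $\beta$ joins another point $p'\in\mathcal P_0$ to $p$, then replacing $\gamma$ by $\beta*\gamma*\overline{f\beta}$ changes neither factor. So $\lambda(f)$ is well defined.

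If $\gamma$ and $\gamma'$ are paths for $f$ and $f'$ starting at $p$, then $\gamma*f\gamma'$ is a path for $ff'$. By (2) and (i), $\lambda$ is a homomorphism.

Finally, let $f_t$ be a path in $\mathcal G$ from $1$ to $f$. Then $\gamma(t)=f_tp$ stays in $\mathcal P_0$, and $w\gamma$ is constant. Hence $\lambda(f)=1$. ∎

**Proposition 3.2.** *Suppose $b^+(X)=2$ and $c$ satisfies (1). Let $\mathfrak M_c\subset\mathrm{Mod}(X)$ consist of the classes that fix $c$ and act on $H$ by elements of $O^+(H)$. Then this action lifts to a homomorphism $\lambda_c:\mathfrak M_c\to\widetilde O(H)$.*

*Proof.* Apply Lemma 3.1 with $\Omega=H_+$, $\mathcal P=\Pi^\circ$, $\mathcal P_0=\Pi^\varnothing$ and $N=\mathrm{sw}$. The hypotheses follow from (SW1)–(SW3). ∎

### 3.3 The symplectic lift

**Proposition 3.3.** *Let $(S,\omega)$ be a Kähler K3 surface, let $h=[\omega]$, and let $\delta\in H^2(S;\mathbb Z)$ be a root with $\delta\cdot h=0$. Put $V=h^\perp\subset H^2(S;\mathbb R)$. Let $\mathfrak M_\delta\subset\pi_0\mathrm{Symp}(S,\omega)$ consist of the classes that fix $\delta$ and act on $V$ by elements of $O^+(V)$. Then this action lifts to a homomorphism $\mathfrak M_\delta\to\widetilde O(V)$.*

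*Proof.* Here $b=3$, and $c=2\delta$ satisfies (1).

Let $\mathcal J$ be the contractible space of $\omega$-compatible almost complex structures. For $J\in\mathcal J$, let $g_J$ be the associated metric and $A_J$ the canonical connection on the anticanonical bundle. For $r>0$ put
$$p^\pm(J,r)=\bigl(g_J,\ \pm(iF^+_{A_J}+r\omega)\bigr)\in\Pi .$$
The maps $p^\pm$ are equivariant under symplectomorphisms.

We use Taubes's vanishing theorem ([Ta]; see [N, Theorem 3.3.29]). It says that if $\epsilon\in H^2(S;\mathbb Z)$ is nonzero and $\epsilon\cdot h\le0$, then for all sufficiently large $r$ the canonical spin$^c$ structure twisted by $\epsilon$ has no solutions at $p^+(J,r)$. The threshold for $r$ depends only on bounds for the curvature and the Nijenhuis tensor. It is therefore uniform on compact subsets of $\mathcal J$, which is the form used in [Kr, Sm].

Taking $\epsilon=\delta$ shows that $p^+(J,r)$ is empty for large $r$. Taking $\epsilon=-\delta$ and applying charge conjugation shows the same for $p^-(J,r)$. Define
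$$\mathcal T=\{(J,r)\in\mathcal J\times(0,\infty):\ p^+(J,r')\text{ and }p^-(J,r')\text{ are empty for all }r'\ge r\}.$$
This space is nonempty and weakly contractible. Indeed, given a sphere in $\mathcal T$, fill its $J$-component by a ball in $\mathcal J$. Then raise its $r$-component to a constant exceeding the threshold on that ball.

Put $H_+^{\pm}=\{x\in H_+:\pm x\cdot h>0\}$. These two sets are contractible, as one sees by shrinking the $V$-component of $x$ to zero. Since $c_1(S)=0$ and $\delta\cdot h=0$,
$$w(p^\pm(J,r))\cdot h=\pm rh^2.$$
So $w\circ p^\pm$ takes values in $H_+^\pm$.

Let $\Omega$ be the space of paths in $H_+\simeq S^2$ that start in $H_+^+$ and end in $H_+^-$. It is connected, and $\pi_1\Omega=\pi_2H_+=\mathbb Z$. Explicitly, a loop in $\Omega$ is an annulus in $H_+$. Its class is the degree of the sphere obtained by capping the two boundary circles inside $H_+^+$ and $H_+^-$. The map
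$$V_+\to\Omega,\qquad x\mapsto\bigl(t\mapsto\cos(\pi t)\,h+\sin(\pi t)\,x\bigr)$$
is $O^+(V)$-equivariant. It induces an isomorphism on $\pi_1$, because the meridians sweep out a 2-sphere once.

Let $\mathcal P$ be the space of triples $(t_+,t_-,p)$, where $t_\pm\in\mathcal T$ and $p$ is a path in $\Pi^\circ$ from $p^+(t_+)$ to $p^-(t_-)$. It is path-connected, because $\mathcal T$ is path-connected and $\Pi^\circ$ is simply connected. Composition with $w$ gives an equivariant map $\mathcal P\to\Omega$. Let $\mathcal P_0$ be the subset on which $p$ lies entirely in $\Pi^\varnothing$. It is nonempty by (SW1).

A path in $\mathcal P$ with endpoints in $\mathcal P_0$ gives a square in $\Pi^\circ$ with boundary in $\Pi^\varnothing$. Let $N$ be the count $\mathrm{sw}$ of this square. Condition (i) of Lemma 3.1 follows from (SW1) and (SW2).

A closed path gives an annulus whose boundary circles are images under $p^\pm$ of loops in $\mathcal T$. Cap them by images of discs in $\mathcal T$. The caps consist of empty parameters, and $w$ maps them into $H_+^\pm$. Applying (SW3) to the resulting sphere gives condition (ii). ∎

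## 4. Proof of Theorem A

### 4.1 Periods

Let $\Lambda$ be the K3 lattice. Let $\mathcal K$ be the manifold of pairs $(P,\kappa)$ such that $P\subset\Lambda_{\mathbb R}$ is an oriented positive 2-plane, $\kappa\in P^\perp$ has positive square, and no root is orthogonal to both $P$ and $\kappa$. We use the following consequences of the Torelli theorems and the surjectivity of the refined period map [BHPV, Chapter VIII].

* Each $(P,\kappa)\in\mathcal K$ determines a marked K3 surface with period $P$ on which $\kappa$ is a Kähler class. It is unique up to unique isomorphism.
* These surfaces form a smooth fibre bundle over $\mathcal K$, locally pulled back from a Kuranishi family by $(P,\kappa)\mapsto P$. The action of $O(\Lambda)$ on $\mathcal K$ lifts to this bundle, by change of marking.

A real $(1,1)$-class in the positive cone is Kähler if and only if it is positive on every smooth rational curve. By Riemann–Roch, if a root $\alpha$ has type $(1,1)$, then $\alpha$ or $-\alpha$ is effective.

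### 4.2 A family containing ten curves

Choose a polynomial $\beta(t)$ of degree 7 with simple roots, six in $|t|<1$ and one in $1<|t|<2$. Let $\pi:S_0\to\mathbb{CP}^1$ be the minimal elliptic surface
$$y^2=x^3+\beta(t).$$
It is a K3 surface with seven cuspidal fibres and a fibre of type $\mathrm{II}^*$ at $\infty$.

The zero section and the components of the $\mathrm{II}^*$ fibre are ten $(-2)$-curves $C_1,\dots,C_{10}$. Number them so that $C_1,\dots,C_9$ form a chain and $C_{10}$ meets $C_7$. Their classes $r_i$ span a sublattice $N\cong U\oplus E_8$ of $\Lambda=H^2(S_0;\mathbb Z)$.

The complement $N^\perp$ is even unimodular of signature $(2,10)$, so we identify it with $\Lambda_0$. By Lemma 2.3, $\Gamma$ acts on $\Lambda=N\oplus\Lambda_0$, fixing $N$.

Put
$$\theta=30r_1+61r_2+93r_3+126r_4+160r_5+195r_6+231r_7+153r_8+76r_9+115r_{10}.$$
Then $\theta\cdot r_i=1$ for all $i$, and $\theta^2=1240$. Thus $\theta$ is nef on $S_0$, and an irreducible curve of $\theta$-degree zero is disjoint from every $C_i$. Hence an effective class of $\theta$-degree zero lies in $\Lambda_0$. It follows that *no root of $N$ is orthogonal to $\theta$.*

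Let $D$ be the component of the space of oriented positive 2-planes in $(\Lambda_0)_{\mathbb R}$ that contains the period $P_0$ of $S_0$. It is contractible. Consider the open disc bundle
$$\mathcal D=\{(P,v):P\in D,\ v\in(\Lambda_0)_{\mathbb R}\cap P^\perp,\ -v^2<1/4\}.$$

**Lemma 4.1.** *Let $(P,v)\in\mathcal D$. If $\alpha\notin\Lambda_0$ is a root orthogonal to $P$, then $|\theta\cdot\alpha|>|v\cdot\alpha|$.*

*Proof.* Write $\alpha=x+y$ with $0\ne x\in N$ and $y\in\Lambda_0$. If $y=0$, then $\theta\cdot\alpha\ne0=v\cdot\alpha$.

Otherwise $y$ is a nonzero lattice vector in the negative definite space $(\Lambda_0)_{\mathbb R}\cap P^\perp$. So $x^2=-2-y^2\ge0$. Since $N$ has signature $(1,9)$, the integer $m=\theta\cdot x$ is nonzero and satisfies $m^2\ge\theta^2x^2\ge x^2$. Hence $-y^2=x^2+2\le3m^2$. Cauchy–Schwarz gives $|v\cdot y|\le\frac{\sqrt3}{2}|m|<|m|$. ∎

Let $\widetilde B\subset\mathcal D$ be the set of $(P,v)$ such that no root of $\Lambda_0$ is orthogonal to both $P$ and $v$. Its complement is a locally finite union of closed submanifolds of codimension three. Hence $\widetilde B$ is simply connected.

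By Lemma 4.1, $(P,v)\mapsto(P,\theta+v)$ is a $\Gamma$-equivariant map $\widetilde B\to\mathcal K$. The group $\Gamma$ is discrete and torsion-free, so it acts freely and properly on $D$ and on $\widetilde B$. We obtain a smooth family of K3 surfaces
$$\mathcal S\to B=\widetilde B/\Gamma,\qquad\pi_1B=\Gamma,$$
whose monodromy on cohomology is the given action on $\Lambda$.

**Lemma 4.2.** *The marked surface $S_0$ is a fibre over $\widetilde B$. In every fibre, each $r_i$ is represented by a unique smooth rational curve.*

*Proof.* Let $\kappa_0$ be a Kähler class on $S_0$, and let $v_0$ be its component in $(\Lambda_0)_{\mathbb R}$. For small $t>0$, the pair $(P_0,tv_0)$ lies in $\mathcal D$, and $\theta+tv_0$ lies in the positive cone. Let $\alpha$ be the class of a smooth rational curve.

* If $\alpha\in\Lambda_0$, then $(\theta+tv_0)\cdot\alpha=t\,\kappa_0\cdot\alpha>0$.
* Otherwise $(\theta+tv_0)\cdot\alpha>0$ by Lemma 4.1 and the nefness of $\theta$.

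So $\theta+tv_0$ is Kähler. This proves the first assertion.

Now consider the fibre over any $(P,v)\in\widetilde B$. Since $\theta\cdot(\theta+v)=\theta^2>0$, the class $\theta$ lies in its positive cone. By Lemma 4.1, $\theta$ is nonnegative on every $(-2)$-curve, so $\theta$ is nef. An irreducible curve of $\theta$-degree zero is a $(-2)$-curve by the Hodge index theorem. Its class lies in $\Lambda_0$ by Lemma 4.1.

The root $r_i$ is effective, because $(\theta+v)\cdot r_i=1$. As $\theta\cdot r_i=1$, a divisor in this class has the form $C+F$, where $C$ is irreducible and $F$ is zero or effective with $[F]\in\Lambda_0\cap P^\perp$. Then
$$-2\le C^2=(r_i-[F])^2=-2+F^2.$$
The lattice $\Lambda_0\cap P^\perp$ is negative definite, so $F=0$. An irreducible curve of square $-2$ on a K3 surface is smooth, rational, and unique in its class. ∎

These curves vary holomorphically in the Kuranishi families restricted to $D$. Indeed, $r_i$ stays of type $(1,1)$, and $H^1(\mathcal O(C_i))=0$, so the defining section extends. Distinct curves have intersection number 0 or 1, and the dual graph is a tree. Their union is therefore a fibrewise simple normal crossings divisor $\mathcal C\subset\mathcal S$.

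### 4.3 Removing the curves

Choose a smooth Hermitian metric on $\mathcal O(\mathcal C)$, and let $\mu:\mathcal S\to[0,\infty)$ be the squared norm of the canonical section. Near a point of $\mathcal C$, in fibrewise holomorphic coordinates, $\mu$ equals $e^\phi|z_1|^2$ or $e^\phi|z_1z_2|^2$ with $\phi$ smooth. In both cases
$$z_1\partial_{z_1}\log\mu=1+z_1\partial_{z_1}\phi .$$
So $\mathcal C$ has a neighbourhood in which $\mu$ has no fibrewise critical points off $\mathcal C$.

By properness, there is a smooth function $\varepsilon:B\to(0,\infty)$ such that $\mu$ has no fibrewise critical point in $\{0<\mu\le\varepsilon\}$. By Ehresmann's theorem, $\{\mu\ge\varepsilon\}\to B$ is a smooth bundle of compact manifolds with boundary. Let $M\subset S_0$ be its fibre.

The closure of $S_0\setminus M$ is a regular neighbourhood of $\bigcup C_i$. It is the plumbing on a star-shaped tree with all weights $-2$ and arms of lengths $1,2,6$. Its boundary $Y=\partial M$ is Seifert fibred over $S^2$ with multiplicities $2,3,7$. It is a homology sphere because $N$ is unimodular. Thus $Y\cong\Sigma(2,3,7)$ up to orientation, and $H^2(M;\mathbb Z)=\Lambda_0$.

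Write $\mathrm{Diff}_\partial(M)$ for the group of diffeomorphisms that are the identity near $Y$.

**Proposition 4.3.** *There are a finite-index subgroup $\Gamma'\subset\Gamma$ and a subgroup $G_M\subset\pi_0\mathrm{Diff}_\partial(M)$ such that the action on $H^2(M;\mathbb Z)$ maps $G_M$ onto $\Gamma'$, with kernel generated by the boundary Dehn twist.*

*Proof.* The monodromy of the bundle is a homomorphism $\Gamma\to\pi_0\mathrm{Diff}(M)$ inducing the given faithful action on $\Lambda_0$. Restriction to the boundary gives an exact sequence
$$\pi_1\mathrm{Diff}(Y)\to\pi_0\mathrm{Diff}_\partial(M)\to\pi_0\mathrm{Diff}(M)\to\pi_0\mathrm{Diff}(Y).$$

McCullough and Soma [MS] proved that $\mathrm{Isom}(Y)\to\mathrm{Diff}(Y)$ is a homotopy equivalence when $Y$ is a closed orientable Seifert manifold, with its geometric metric, whose base is a hyperbolic sphere with three cone points. Hence $\pi_0\mathrm{Diff}(Y)$ is finite, and $\pi_1\mathrm{Diff}(Y)$ is generated by the Seifert circle action. The first map sends this generator to the boundary Dehn twist.

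Let $\Gamma'$ be the kernel of $\Gamma\to\pi_0\mathrm{Diff}(Y)$. Let $G_M$ be the preimage in $\pi_0\mathrm{Diff}_\partial(M)$ of the image of $\Gamma'$ in $\pi_0\mathrm{Diff}(M)$. ∎

### 4.4 An embedding

**Proposition 4.4.** *The manifold $M$ embeds smoothly in $2\mathbb{CP}^2\#11\overline{\mathbb{CP}}{}^2$, preserving orientation.*

*Proof.* Since $M$ misses the fibre at infinity, it lies in $Z=\pi^{-1}\{|t|\le t_0\}$ for some $t_0>2$. We embed $Z$.

Put $E^\circ=\pi^{-1}\{|t|\le1\}$. Write $\beta=\beta_6\cdot(t-t_7)$, where $t_7$ is the root outside the unit disc. On that disc, $t-t_7$ has a holomorphic sixth root. Rescaling $x$ and $y$ therefore identifies $E^\circ$ with the part over the disc of the rational elliptic surface
$$E(1):\ y^2=x^3+\beta_6(t),\qquad E(1)\cong\mathbb{CP}^2\#9\overline{\mathbb{CP}}{}^2 .$$
All singular fibres of this surface lie over the disc. So $E(1)=E^\circ\cup(T^2\times D^2)$. Use coordinates $(x_1,x_2,x_3)$ on $\partial E^\circ=\mathbb R^3/\mathbb Z^3$, where $x_3$ parametrizes $\partial D^2$.

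The manifold $Z$ contains one more cuspidal fibre. It is therefore obtained from $E^\circ$ by attaching two 2-handles along curves that lie in distinct fibres and form a basis of $H_1(T^2)$ [GS, §§7.3, 8.2]. We may take these curves to be
$$a=\{(s,0,0)\},\qquad b=\{(0,s,\tfrac12)\}.$$
Both framings are $-1$ relative to the translation-invariant framing.

By Matumoto's theorem ([Ma]; [GS, Theorem 8.3.11]), every orientation-preserving diffeomorphism of $\partial E^\circ$ extends over $E^\circ$. Apply this to $(x_1,x_2,x_3)\mapsto(x_2,x_3,x_1)$. It follows that $Z$ is also obtained by attaching $(-1)$-framed handles along the disjoint curves
$$a'=\{(0,0,s)\},\qquad b'=\{(s,\tfrac12,0)\}.$$

The curve $a'$ bounds the disc $\{0\}\times D^2$ outside $E^\circ$, and this disc induces framing $0$. Blow up an interior point of the disc. Its proper transform induces framing $-1$. So $E^\circ$ together with the first handle embeds in $E(1)\#\overline{\mathbb{CP}}{}^2$.

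Push $b'$ along a collar into the complement of this embedded piece. Frame the pushed circle by the $(-1)$-framing of $b'$ together with the collar direction. Perform surgery on it, replacing $S^1\times D^3$ by $D^2\times S^2$. The collar annulus, capped by $D^2\times\{\mathrm{pt}\}$, is a disc in the complement. It has boundary $b'$ and induces framing $-1$. Its neighbourhood is the second handle.

Thus $Z$ embeds in a manifold obtained from $\mathbb{CP}^2\#10\overline{\mathbb{CP}}{}^2$ by surgery on a circle. In a simply connected non-spin 4-manifold, such a surgery with either framing is a connected sum with $\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2$ [GS, §5.2]. ∎

### 4.5 Conclusion

Embed $M$ as in Proposition 4.4, and blow up $n-11$ points outside it. This gives $X=M\cup_YW$. Since $Y$ is a homology sphere, there is an orthogonal decomposition
$$H^2(X;\mathbb Z)=\Lambda_0\oplus H^2(W;\mathbb Z).$$
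For $n=11$, the second summand is unimodular and negative definite of rank one. So in general it is $\langle-1\rangle^{n-10}$.

Let $c$ be the sum of its standard generators. Since $\Lambda_0$ is even, $c$ is characteristic. Moreover,
$$c^2=10-n=\sigma(X)+8.$$

**Parts (1) and (2).** Let $G\subset\mathrm{Mod}(X)$ be the image of $G_M$ under extension by the identity on $W$. Let $\tau$ be the image of the boundary Dehn twist. The group $G$ fixes $c$ and acts on $H=H^2(X;\mathbb R)$ as $\Gamma'$, with kernel $\langle\tau\rangle$. In particular, $G\subset\mathfrak M_c$. Proposition 3.2 and Lemma 2.2 give (1) and (2).

**Part (4).** A splitting over a finite-index subgroup would restrict to a splitting over a finite-index subgroup of $\Gamma$, with image in $\mathfrak M_c$. Composing it with $\lambda_c$ would split Deligne's extension over that subgroup, which is impossible.

**Part (3).** Let $T$ be the Torelli group. Let $\mathcal O$ be the set of all characteristic classes satisfying (1). For $c'\in\mathcal O$, define a homomorphism $\varphi_{c'}:T\to\mathbb Z$ by $\lambda_{c'}(f)=z^{\varphi_{c'}(f)}$; compare the invariants in [Qi, BT]. Formula (3) gives
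$$\varphi_{c'}(f)=[w\gamma]-\mathrm{sw}(\gamma)$$
for any path $\gamma$ in $\Pi^\circ$ from an empty parameter $p$ to $fp$. By (SW2),
$$\varphi_{gc'}(gfg^{-1})=\pm\varphi_{c'}(f)\qquad\text{for all }g\in\mathrm{Mod}(X). \tag{4}$$

We claim that, for fixed $f\in T$, only finitely many $\varphi_{c'}(f)$ are nonzero. Choose a path of metrics $g_s$ from $g_0$ to $fg_0$. The planes $H^+_{g_s}$ form a loop in the contractible space of positive 2-planes in $H$. Fill this loop by a disc, with compact image $\Delta$.

The standard a priori estimate gives a constant $C>0$, independent of $c'$, such that a solution at some $(g_s,0)$ forces $(c'^+)^2\le C$. Let $c'_P$ denote the projection of $c'$ to a plane $P$. Only finitely many $c'\in\mathcal O$ satisfy $(c'_P)^2\le C$ for some $P\in\Delta$. Indeed, $c'^2$ is fixed, so this inequality bounds the positive definite norm $2(c'_P)^2-c'^2$.

For every other $c'$, the path $\gamma(s)=(g_s,0)$ consists of empty parameters. Also $w\gamma$ extends over the disc by $P\mapsto-2\pi c'_P\in H_+$. Hence $\varphi_{c'}(f)=0$, which proves the claim.

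We obtain a homomorphism $\varphi:T\to\bigoplus_{\mathcal O}\mathbb Z$. The finite residual $R=R(\mathrm{Mod}(X))$ is normal. It lies in $T$, because $O(H^2(X;\mathbb Z))$ is residually finite. It contains $\tau^2$, and $\varphi_c(\tau^2)\ne0$ by Lemma 2.2.

By Wall's theorem [W], every isometry of $H^2(X;\mathbb Z)$ is induced by a diffeomorphism. The orbit of $c$ under this arithmetic group is infinite, by the Borel density theorem. So (4) shows that $\varphi(R)$ is not supported on finitely many coordinates. It is therefore an infinitely generated subgroup of a free abelian group, and hence free abelian of infinite rank. This completes the proof of Theorem A. ∎

## 5. Proof of Theorem B

Write the K3 lattice as $\Lambda=U\oplus\Lambda_0\oplus E_8$. Embed $L\subset\Lambda_0$ as in Lemma 2.3, and let $\delta$ be a root in the last summand.

**Lemma 5.1.** *For every sufficiently large $d$, there is a primitive $h\in\Lambda$ of square $2d$, orthogonal to $L$ and to $\delta$, with the following property. The only roots orthogonal both to $h$ and to some positive 2-plane in $L_{\mathbb R}$ are $\pm\delta$.*

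*Proof.* Let $K$ be the orthogonal complement of $L$ in $\Lambda_0\oplus E_8$. It is negative definite of rank 15, and it contains the last $E_8$ as a summand. Put
$$K'=K\cap\delta^\perp,\qquad\mathcal N=\{\nu\in K^*:\nu^2\ge-2\}\setminus\{0,\pm\delta\}.$$
The set $\mathcal N$ is finite and nonempty. Since $\delta$ is primitive in $K^*$, no element of $\mathcal N$ is proportional to $\delta$. Each $\nu\in\mathcal N$ therefore defines a nonzero integral linear form on $K'$.

Choose an odd prime $p$ so large that:

* the quadratic form $k^2/2$ on $K'/pK'\cong\mathbb F_p^{14}$ is nondegenerate;
* the linear forms given by $\mathcal N$ are all nonzero modulo $p$;
* $p^{13}-p^7>2|\mathcal N|p^{12}$.

For each $a\in\mathbb F_p$, the quadric $k^2/2=a$ has at least $p^{13}-p^7$ points. Its intersection with a linear hyperplane is the zero set of a nonzero quadratic polynomial in 13 variables, so it has at most $2p^{12}$ points. Hence for every $d$ there is $k\in K'$ such that
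$$k^2/2\equiv d\pmod p,\qquad\nu\cdot k\not\equiv0\pmod p\quad\text{for all }\nu\in\mathcal N .$$

Now let $d>p^2$. Let $e,e'$ be the standard basis of the first summand $U$, and put
$$m=(d-k^2/2)/p,\qquad h=pe+me'+k.$$
Then $h^2=2d$. The vector $h$ is primitive because $k\notin pK$.

Let $\alpha$ be a root orthogonal to $h$ and to a positive 2-plane in $L_{\mathbb R}$. Write
$$\alpha=xe+ye'+\nu+l,\qquad x,y\in\mathbb Z,\quad \nu\in K^*,\quad l\in L^*.$$
Then $l^2\le0$, with equality only if $l=0$. Using $0=\alpha\cdot h=xm+yp+\nu\cdot k$, we find
$$-2\le-2-l^2=2xy+\nu^2=\Bigl(\nu-\frac xp\,k\Bigr)^2-\frac{2d}{p^2}\,x^2 .$$
Since $K$ is negative definite and $d>p^2$, this forces $x=0$.

Therefore $\nu^2\ge-2$ and $\nu\cdot k=-yp\equiv0\pmod p$. By the choice of $k$, we get $\nu\in\{0,\pm\delta\}$, and then $y=0$. If $\nu=0$, then $\alpha\in\Lambda\cap L_{\mathbb R}=L$, which has no roots. So $\nu=\pm\delta$. This gives $l^2=0$, and $\alpha=\pm\delta$. ∎

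*Proof of Theorem B.* Take $h$ as in Lemma 5.1, and put $V=h^\perp\subset\Lambda_{\mathbb R}$. The group $\Gamma$ acts on $\Lambda$, fixing $h$ and $\delta$. Let $D_L$ be a component of the space of oriented positive 2-planes in $L_{\mathbb R}$. Set
$$\widetilde B=\{(P,u):P\in D_L,\ u\in P,\ u^2=1\}.$$
This is a circle bundle over a contractible space, and $\Gamma$ acts on it freely and properly. So $B=\widetilde B/\Gamma$ satisfies
$$1\to\mathbb Z\to\pi_1B\to\Gamma\to1. \tag{5}$$

Let $\mathcal H$ be the set of oriented positive 2-planes in $V$ that are orthogonal to some root $\alpha\in h^\perp$ other than $\pm\delta$. It is closed, by local finiteness, and $\Gamma$-invariant. It is disjoint from $D_L$ by Lemma 5.1.

Using a partition of unity on $D_L/\Gamma$, choose a smooth $\Gamma$-invariant function $\varepsilon:D_L\to(0,\infty)$ so small that all the oriented planes
$$P_u=\{x+\varepsilon(P)(x\cdot u)\,\delta:x\in P\},\qquad(P,u)\in\widetilde B,$$
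are positive and lie outside $\mathcal H$. No $P_u$ is orthogonal to $\delta$, since $(u+\varepsilon\delta)\cdot\delta=-2\varepsilon$. Thus $(P,u)\mapsto(P_u,h)$ is a $\Gamma$-equivariant map $\widetilde B\to\mathcal K$.

We obtain a smooth family of K3 surfaces over $B$ on which $h$ is fibrewise ample. Smoothly varying Kähler forms in the class $h$ exist locally over $B$, and a partition of unity on $B$ patches them together. By Moser's theorem, the family is a symplectic fibre bundle.

Its fibre is symplectomorphic to the given $(S,\omega)$. This follows from Moser's theorem and the connectedness of the moduli space of primitively polarized K3 surfaces of degree $2d$ [H, Chapter 6].

Let $G$ be the image of the monodromy $\pi_1B\to\pi_0\mathrm{Symp}(S,\omega)$. Let $\tau$ be the image of a generator of the subgroup $\mathbb Z$ in (5). The group $G$ fixes $\delta$ and acts on $V$ as $\Gamma$, with kernel $\langle\tau\rangle$. In particular, $G\subset\mathfrak M_\delta$.

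By Proposition 3.3 and Lemma 2.2, $G$ is isomorphic to a finite-index subgroup of $\widetilde{\mathrm{Sp}}_4(\mathbb Z)$, and $\tau^2$ is the required element of infinite order. ∎
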